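\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mm}{/\!\!/}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prim}{Prim}
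\DeclareMathOperator*{\colim}{colim}
\renewcommand{\thepart}{\Roman{part}}

\title{The Galois Closure of the Telescopic Sphere at All Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lubin--Tate theory $E_n$ is the colimit of a tower of finite Galois extensions of the $T(n)$-local sphere, at every height and every prime, including the prime $2$. Thus the telescope conjecture holds over the separable closure of the sphere, and its failure is exactly a failure of descent for the Morava stabilizer group. Two of the ingredients are of independent interest. One says that the $MU$-Hurewicz map of a connective $p$-torsion $\EE_2$-ring is an $F$-isomorphism onto the primitives. The other is a form of Drinfeld rigidity over Ravenel's spectra $X(N)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

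This paper is about how much of the $K(n)$-local category can be seen from finite complexes. Our main result, Theorem~\ref{thm:main}, is an equivalence
\[
L_{T(n)}\colim_N R_N\simeq E_n ,
\]
valid for all $n\geq 1$ and all primes $p$. Here $T(n)$ is the telescope of a $v_n$-self map, $E_n$ is Lubin--Tate theory, and the $R_N$ are finite Galois extensions of $L_{T(n)}S^0$. The force of the statement lies in the contrast between its two sides. Each $R_N$ is dualizable over the telescopic sphere and, for $n\geq2$, is not $K(n)$-local. The colimit is even periodic and complex orientable.

We first give some context. Computations in the $K(n)$-local category rest on the theorem of Devinatz, Hopkins and Rognes \cite{DH,Rognes} that $E_n$ is a Galois extension of $L_{K(n)}S^0$, with group the Morava stabilizer group $\GG_n$. Picard groups are a good example. Beaudry, Bobkova, Goerss, Henn, Pham and Stojanoska \cite{BBGHPS} compute the exotic Picard group at $n=p=2$ from the subgroups and finite quotients of $\GG_2$. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} compute the algebraic Picard group at all heights from the action of $\GG_n$ on $\pi_0E_n$. The authors of \cite{BBGHPS} also ask, following Mahowald, which exotic elements come from finite complexes. Any question of this kind passes through the $T(n)$-local category. To use the same methods there, one has to
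\begin{enumerate}
\item lift the finite Galois extensions of $L_{K(n)}S^0$ to $L_{T(n)}S^0$,
\item identify the colimit of these lifts, and
\item descend from the colimit to the sphere.
\end{enumerate}

For $n=1$ the two localizations agree, by Mahowald and Miller \cite{Mahowald,Miller}, so let $n\geq2$. Carmeli, Schlank and Yanovski \cite{CSY} did (1) for abelian extensions. Burklund, Clausen and Levy have announced (1) in general; see \cite{Keidar}. We know of no written proof and give one in Section~\ref{sec:tower}, but the statement is theirs. Step (3) fails. Burklund, Hahn, Levy and Schlank \cite{BHLS} disproved the telescope conjecture by showing that descent already fails along the cyclotomic tower.

We settle (2). The answer shows that the mechanism found in \cite{BHLS} is the only one: a spectrum is $K(n)$-acyclic if and only if each of its $v_n$-periodic classes dies in some $R_N$. It also gives a general sufficient condition for a ring spectrum to satisfy the telescope conjecture (Corollary~\ref{cor:stab}). Finally, it shows that every invertible $T(n)$-local spectrum is a Galois twist of a sphere (Corollary~\ref{cor:pic}). We do not answer Mahowald's question, which also involves the lower heights and a finiteness obstruction.

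The plan is to orient $R_N$ to higher and higher order as $N$ grows. Partial orientations are classified by Ravenel's spectra $X(N)$, and we use three facts about them.

The first is a general source of homotopy classes. If $B$ is a connective $\EE_2$-ring in which $p$ is nilpotent, then every even primitive in $MU_*B$ has a spherical $p^k$-th power (Theorem~\ref{thm:F}). This is an analogue of Quillen's $F$-isomorphism theorem \cite{Quillen}. Playing $p$-th powers against a vanishing line is the method of Hopkins and Smith \cite{HS}. The additional point is that the first differential on $x^Q$ has length at least linear in $Q$.

The second is a Weierstrass preparation theorem for $X(k)\to X(k+1)$. It produces $X(N)$-modules which are finite over the telescope, and so shows that $T(n)$-local descent along $X(N)$ is effective (Theorem~\ref{thm:desc}). We construct $R_N$ by this descent.

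The third is the heart of the matter. The homology of $X(N)$ has $N-1$ polynomial generators, and we want $N-1$ homotopy classes which cut out an \'etale subscheme. The classes in the range where $X(N)$ agrees with $MU$ leave us $n$ equations short. Taking $p$-th powers does not help, since it destroys \'etaleness. Theorem~\ref{thm:rigid} supplies the missing equations. Its model is Drinfeld's rigidity lemma \cite[\S1.1]{Katz}: if a point $P$ of a formal group is known modulo a nilpotent ideal, then $[p]P$ is known to much greater accuracy. The closest earlier results on classes of this kind are those of Mahowald, Ravenel and Shick for $y(n)$ \cite{MRS}, and of Nakai and Ravenel in the range where the Adams--Novikov spectral sequence has no room for differentials \cite{NR}. Our argument does not need such a range, and it is the same at all primes.

\subsection*{Notation}
We fix $p$ and $n\geq 2$, and put $q=p^n$. All spectra are $p$-local, and $\wedge$ is the ordinary smash product.
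\begin{enumerate}
\item $E$, $K$, $V$, $T$, $X(N)$, $c_j$ and small spectra are introduced in Section~\ref{sec:background}.
\item $v\in\pi_*V$ is defined before Corollary~\ref{cor:F}.
\item $F$ is the $(2q-2)$-skeleton of $H\FF_p$, chosen to be finite.
\item $U_N$, $H_N$ and $R_N$ are defined in Section~\ref{sec:tower}.
\end{enumerate}

\part{Ring Spectra and Partial Orientations}

\section{The telescopic category}\label{sec:background}

We collect the results we use. Let $E=E_n$ be the Lubin--Tate theory of the Honda formal group over $\FF_q$, and let $K=E/\mathfrak m$ be its residue field. We orient $E$ so that $K$ carries the Honda law, with $[p](x)=v_nx^q$.

\begin{thm}[Nilpotence; {\cite[Theorem 1]{DHS}, \cite[Theorem 3]{HS}}]\label{thm:nilp}\
\begin{enumerate}
\item A homotopy class of a ring spectrum is nilpotent if it is zero in $MU$-homology, or if it is nilpotent in $K(i)$-homology for all $0\leq i\leq\infty$.
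\item A self-map of a connective spectrum which is zero in $MU$-homology has contractible telescope.
\end{enumerate}
\end{thm}

\begin{thm}[Vanishing lines; {\cite[\S4]{DHS}, \cite{HPS}}]\label{thm:line}
For every $\epsilon>0$ there are $r_0$ and $b$ such that the Adams--Novikov spectral sequence of every connective spectrum has $E_{r_0}^{s,t}=0$ for $s>\epsilon(t-s)+b$.
\end{thm}

The first reference gives finite complexes of type $0$ with such lines at $E_2$. The second shows that having such a line on some page is a generic property.

By Burklund's theorem \cite[Theorem 1.3]{Burklund} there is a finite $\EE_2$-ring $V$ with $MU_*V=MU_*/J$, where $J=(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$. Its telescope $T=L_n^fV$ is an $\EE_2$-ring, and it is our model for $T(n)$. We recall that $MU\wedge T$ is Bousfield equivalent to $K(n)$, and that a $T(n)$-local $MU$-module is $K(n)$-local \cite{Ravenel,Hovey}. If $Y$ is a $T$-module, then $E_*Y=\pi_*(E\wedge Y)$ is a discrete $\GG_n$-module. Morava's change of rings theorem \cite{Devinatz} identifies the comodule primitives:
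\begin{equation}\label{eq:morava}
\Prim MU_*Y\cong(E_*Y)^{\GG_n}.
\end{equation}

\begin{defn}
A spectrum is \emph{small} if it lies in the thick subcategory generated by $T$.
\end{defn}

\begin{lem}\label{lem:small}
A non-zero small spectrum $Z$ generates the same thick subcategory as $T$. The class of non-zero small spectra is closed under smash products.
\end{lem}

\begin{proof}
The spectrum $Z$ is a retract of the $L_n^f$-localization of a finite spectrum. Maps between such localizations are fractions of maps of finite spectra. Hence $Z\vee\Sigma Z$, the cofiber of the complementary idempotent, is $L_n^fY$ for a finite $Y$, necessarily of type $n$. Now use the thick subcategory theorem \cite{HS}.
\end{proof}

\begin{lem}\label{lem:nil}
Let $B=B_0\wedge T$, with $B_0$ an $\EE_1$-ring, and let $f$ be a self-map of a perfect $B$-module $W$. If $W[f^{-1}]$ is $K(n)$-acyclic, then $f$ is nilpotent. In particular, $W=0$ if $W$ is $K(n)$-acyclic.
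\end{lem}

\begin{proof}
The spectrum $\End_B(W)[f^{-1}]=\Hom_B(W,W[f^{-1}])$ is in the thick subcategory generated by $W[f^{-1}]$. So it is $K(i)$-acyclic for all $i$, and Theorem~\ref{thm:nilp}(1) applies.
\end{proof}

Let $X(N)$ be the Thom spectrum over $\Omega SU(N)$ \cite{Ravenel,DHS}. These are $\EE_2$-rings with colimit $MU$, and
\[
MU_*X(N)=MU_*[b_1,\dots,b_{N-1}]\subseteq MU_*MU .
\]
The map $X(N)\to MU$ is an isomorphism on $\pi_i$ for $i\leq 2N-2$, and the orientation of $MU$ lifts to a class $x\in X(N)^2(\CP^N)$. We choose polynomial generators $x_k\in\pi_{2k}MU$ which map to zero in $K_*$ whenever $k+1$ is not a power of $p$. We write
\[
[p](x)=\sum_j c_jx^j,\qquad c_j\in\pi_{2j-2}MU,\qquad v_n=c_q .
\]
Let $h$ denote the $MU$-Hurewicz map and $I_n=(p,v_1,\dots,v_{n-1})$.

\begin{lem}\label{lem:formulas}
Modulo $I_n$ and polynomials in $b_1,\dots,b_{k-1}$, we have
\[
h(c_{q(k+1)})\equiv v_n^{k+1}b_k-v_nb_k^q .
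\]
If $k+1$ is not a power of $p$, then $h(x_k)$ is congruent to a unit multiple of $b_k$.
\end{lem}

\begin{proof}
Modulo $I_n$ we have $[p](x)=\phi(x^q)$ with $\phi(y)=v_ny+\cdots$. Put $b(y)=\sum b_iy^{i+1}$ and $b^{(q)}(y)=\sum b_i^qy^{i+1}$. The map $h$ carries $[p]$ to $b\circ[p]\circ b^{-1}$, so it carries $\phi$ to $b\circ\phi\circ(b^{(q)})^{-1}$. Take the coefficient of $y^{k+1}$. The second statement is the Milnor--Novikov description of the generators.
\end{proof}

For an $\EE_2$-ring $A$ and $\chi\in\pi_*A$, let $A\mm\chi$ be the free $\EE_1$-$A$-algebra on a null-homotopy of $\chi$. It has a James filtration whose associated graded is the free $A$-module on the powers of a class of degree $|\chi|+1$.

\section{Powers of primitives}\label{sec:F}

A homomorphism of commutative rings in which $p$ is nilpotent is an \emph{$F$-isomorphism} if its kernel consists of nilpotent elements and each element of the target has a $p^k$-th power in the image. For graded rings we consider only homogeneous elements. We will often use that, in such a ring, two elements with nilpotent difference have the same $p^k$-th power for large $k$.

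\begin{lem}\label{lem:frob}
Let $A$ be an $\EE_2$-algebra in decreasingly filtered spectra, with $p^c=0$ in $\pi_0A^0$. Let $x\in\pi_{2d}(A^e/A^{e+1})$, let $r$ be a power of $p$, and put $Q=p^cr$. Then $x^Q$ lifts to $\pi_{2dQ}(A^{eQ}/A^{eQ+r+1})$.
\end{lem}

\begin{proof}
Let $S^m(e)$ be $S^m$ in filtrations $\leq e$ and zero above. The class $x$ amounts to a map $y\colon S^{2d-1}(e+1)\to A$ together with a null-homotopy of its restriction $\bar y$ to $S^{2d-1}(e)$. Let $P$ be the free filtered $\EE_2$-algebra on $y$, and let $L=P\mm\bar y$. We obtain a filtered $\EE_1$-map $L\to A$, which takes a tautological class $x\in\pi_{2d}\gr^eL$ to the given one.

Give $y$ and the null-homotopy an auxiliary weight $1$, so that $P=\bigvee P_i$ and $L=\bigvee L_w$. The spectrum $\gr P_i$ is concentrated in filtration $(e+1)i$. Since $\bar y$ is canonically null in $\gr P$, the $\gr P$-module $\gr L$ is free on the powers of $x$. Therefore
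\[
\gr^{ew+i}L_w=\gr P_i\cdot x^{w-i},\qquad 0\leq i\leq w .
\]

Let $S^0[z]$ be the free $\EE_1$-algebra on $S^{2d}(e)$, in weight $1$. Changing the null-homotopy by $z$ defines a $P$-algebra map $L\to L\wedge S^0[z]$, which sends $x$ to $x+z$ on associated gradeds. The coefficient of $z^{Q-r}$ is a map $L_Q\to\Sigma^{2d(Q-r)}L_r$ which lowers filtration by $e(Q-r)$. On the $i$-th layer it is multiplication by $\binom{Q-i}{Q-r}$.

For $1\leq i\leq r$ this binomial coefficient is prime to $p$, by Lucas' theorem. So we obtain an equivalence
\[
L_Q^{eQ+1}/L_Q^{eQ+r+1}\simeq\Sigma^{2d(Q-r)}L_r^{er+1}/L_r^{er+r+1},
\]
and it takes the boundary of $x^Q$ to $\binom Qr$ times the boundary of $x^r$. As $p^c$ divides $\binom Qr$, the boundary of $x^Q$ is divisible by $p^c$. It therefore maps to zero in the homotopy of the $A^0$-module $A^{eQ+1}/A^{eQ+r+1}$.
\end{proof}

\begin{thm}\label{thm:F}
Let $B$ be a connective $\EE_2$-ring in which $p$ is nilpotent. Then $h\colon\pi_{2*}B\to\Prim MU_{2*}B$ is an $F$-isomorphism.
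\end{thm}

\begin{proof}
The kernel is nil by Theorem~\ref{thm:nilp}. Suppose $p^c=0$, and consider the filtered $\EE_2$-algebra
\[
A^i=\Tot\tau_{\geq i}(MU^{\wedge\bullet+1}\wedge B).
\]
It has $A^0=B$ and $\pi_i\gr^iA=\Prim MU_iB$. Let $x$ be a primitive of degree $2d$, let $r$ be a power of $p$, and put $Q=p^cr$ and $t=2dQ$. By Lemma~\ref{lem:frob}, $x^Q$ lifts to $\pi_t(A^t/A^{t+r+1})$. The partial totalization $\Tot_r$ of a $(t+r+1)$-connective cosimplicial spectrum is $(t+1)$-connective. Hence $x^Q$ lifts to $\pi_t\Tot_r(MU^{\wedge\bullet+1}\wedge B)$. That is, $d_j(x^Q)=0$ for $j\leq r$.

Apply Theorem~\ref{thm:line} with $2dp^c\epsilon<1$. For large $r$ we have $r\geq r_0$ and $r>\epsilon t+b$, so the differentials $d_j(x^Q)$ with $j>r$ lie in zero groups. Thus $x^Q$ is a permanent cycle. The vanishing line also gives strong convergence, so $x^Q$ is in the image of $h$.
\end{proof}

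A large $p$-power of $v_n$ is primitive in $MU_*/J$. So there is $v\in\pi_*V$ such that $h(v)$ is a $p$-power of $v_n$, and $T=V[v^{-1}]$. We also write $v$ for $h(v)$.

\begin{cor}\label{cor:F}
For every $\EE_2$-ring $B$, the map $\pi_0(B\wedge T)\to E_0(B\wedge T)^{\GG_n}$ is an $F$-isomorphism.
\end{cor}

\begin{proof}
Bounded above spectra are $T$-acyclic, so we may assume that $B$ is connective. Apply Theorem~\ref{thm:F} to $B\wedge V$, invert $v$, and use \eqref{eq:morava}.
\end{proof}

\section{Small modules over $X(N)$}\label{sec:small}

\begin{defn}
A class $g\in\pi_{2*}(X(k+1)\wedge T)$ is \emph{monic} if $h(g)$, as a polynomial in $b_k$, has positive degree and leading coefficient $\pm v^i$ for some $i\in\ZZ$.
\end{defn}

Monic classes exist. By Lemma~\ref{lem:formulas}, $h(c_{q(k+1)})$ is congruent modulo $I_n$ to a polynomial $f_k\in MU_*[b_1,\dots,b_k]$ with leading term $-v_nb_k^q$. It is primitive modulo $I_n$, so a large $p$-power is primitive modulo $J$. By Theorem~\ref{thm:F} there is a monic class $g_k$ such that $h(g_k)$ is a power of $f_k$.

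\begin{prop}[Weierstrass preparation]\label{prop:weier}
If $g$ is monic, then $(X(k+1)\wedge T)/g$ is a perfect $X(k)\wedge T$-module.
\end{prop}

\begin{proof}
We may assume that $h(g)$ has leading term $b_k^d$. Put $A=X(k)\wedge V$. Let $\chi\in\pi_{2k-1}X(k)$ be the attaching map of the bottom cell of $X(k+1)/X(k)$, and put $B_a=A\mm v^a\chi$ for $a\geq0$. There are $A$-algebra maps
\[
B_a\longrightarrow B_0\longrightarrow X(k+1)\wedge V ,
\]
and the first becomes an equivalence when $v$ is inverted. A null-homotopy of $\chi$ in the even ring $MU\wedge A$ gives isomorphisms $MU_*B_a\cong MU_*A[t_a]$. Here $t_a$ maps to $v^at_0$, and $t_0$ maps to $\pm b_k$ modulo $MU_*A$. So the second map is an $MU$-equivalence of connective spectra, hence an equivalence. (This description of $X(k+1)$ is due to Beardsley \cite{Beardsley}.)

Choose $a$ so large that $v^{ad}h(g)=\pm\phi(t_a)$, with $\phi$ a polynomial over $MU_*A$ of degree $d$ and leading coefficient $1$. For some $e$, the class $v^{e+ad}g$ comes from a class $g'\in\pi_*B_a$. Since $v$ is not a zero divisor in $MU_*B_a$, we have $h(g')=\pm v^e\phi(t_a)$.

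Let $B'\to B_a$ be the stage of the James filtration with cells $1,t_a,\dots,t_a^{d-1}$. Let $C$ be the cofiber of the $A$-module map
\[
B'\vee\Sigma^{|g'|}B_a\longrightarrow B_a
\]
given by the inclusion and by right multiplication by $g'$. Division by $\phi$ shows that this map is injective in $MU$-homology, with cokernel killed by $v^e$. As $C$ is connective, Theorem~\ref{thm:nilp}(2) gives $C[v^{-1}]=0$. Thus $(X(k+1)\wedge T)/g\simeq B'[v^{-1}]$.
\end{proof}

\begin{prop}\label{prop:finite}
Let $W$ be a perfect $X(N)\wedge T$-module such that $K_*W$ is finite dimensional over $K_*$. Then $W$ is a perfect $T$-module.
\end{prop}

\begin{proof}
Suppose that $W$ is perfect over $B=X(k+1)\wedge T$. We show that it is perfect over $X(k)\wedge T$. Let $g$ be a monic class of degree zero, obtained from powers of $g_k$ and $v$. Since $B$ is an $\EE_2$-ring, $g$ acts on $W$ by a $B$-module map. The groups $K_0W$ and $K_1W$ are finite, so $g^i-g^j$ acts as zero on them for some $i>j$. By Lemma~\ref{lem:nil}, some power $g'$ of $g^i-g^j$ is null on $W$. Then $W$ is a retract of $(B/g')\wedge_BW$, which is in the thick subcategory generated by $B/g'$. The class $g'$ is monic, so Proposition~\ref{prop:weier} applies.
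\end{proof}

\begin{thm}\label{thm:desc}
For every $N$ there is an $X(N)$-module $Z_N$ whose underlying spectrum is small and non-zero. Hence $T$ lies in the thick $\wedge$-ideal generated by $X(N)$.
\end{thm}

\begin{proof}
Let $Z_N$ be the smash product over $X(N)\wedge T$ of the cofibers of $g_1,\dots,g_{N-1}$. The images $\bar g_k$ of these classes form a regular sequence, and
\[
K_*Z_N\cong K_*[b_1,\dots,b_{N-1}]/(\bar g_1,\dots,\bar g_{N-1})\otimes_{K_*}K_*V .
\]
This is finite dimensional and non-zero, so $Z_N$ is small by Proposition~\ref{prop:finite}. It is a retract of $X(N)\wedge Z_N$, and Lemma~\ref{lem:small} gives the last statement.
\end{proof}

We will also need a small spectrum which looks like an $\FF_p$-module in low degrees.

\begin{prop}\label{prop:Z}
There is a non-zero small spectrum $Z$ such that the unit $S^0\to\End(Z)$ extends over $F$.
\end{prop}

\begin{proof}
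For $q\leq N\leq\infty$, let $Y_N$ be the perfect $X(N)$-module $X(N)/(p,x_1,\dots,x_{q-2})$, where $X(\infty)=MU$. The map $Y_\infty\to H\FF_p$ is $(2q-2)$-connected, so $F\to H\FF_p$ lifts to $Y_\infty$. The $MU$-module $Y_\infty$ has a unital product \cite{Strickland}. Hence the unit of
\[
\End_{MU}(Y_\infty)=\colim_N\End_{X(N)}(Y_N)
\]
extends over $F$. Since $F$ is finite, this happens at a finite stage $N$.

Put $Z=Y_N\wedge_{X(N)}Z_N$. It is small, and the unit of $\End(Z)$ extends over $F$. The polynomials $\bar g_k$ vanish at $b=0$, since $c_{q(k+1)}$ maps to zero in $K_*$. So the origin is in the support of the finite length module $K_*Z_N$. The images of $p,x_1,\dots,x_{q-2}$ in $K_*[b_1,\dots,b_{N-1}]$ also vanish there. Therefore the origin stays in the support as we take their cofibers, and $Z\neq0$.
\end{proof}

\section{Rigidity of the $p$-series}\label{sec:rigid}

The coefficient $c_j$ lies in $\pi_*X(N)$ for $j\leq N$. We now extend this range by a factor of $p^{n-1}$, at the price of coefficients which do not depend on $N$.

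\begin{thm}\label{thm:rigid}
Let $\cE$ be a connective $\EE_1$-ring whose unit extends over $F$. Put $r=p^{n-1}$, let $N\geq r$, and put $M=r(N+1)$. Then for every $j\leq M$, the class $c_j\wedge1\wedge1$ is in the image of
\[
\pi_*(X(N)\wedge\cE\wedge\cE)\longrightarrow\pi_*(MU\wedge\cE\wedge\cE).
\]
\end{thm}

\subsection{Points of the formal group}
Let $\cF$ be the category of filtered spectra $D^0\leftarrow D^1\leftarrow\cdots$ with $D^i=0$ for $i>M$. Its smash product is Day convolution followed by the quotient by filtration $M+1$. Let $D_{<k}$ be the quotient of $D$ by filtration $k$. This is a symmetric monoidal localization.

For $k\geq1$, give $S^1$ the increasing filtration in which the identity appears at stage $0$ and all other points at stage $k$. This is a filtered commutative monoid. The bar construction on its suspension spectrum is a filtered bialgebra \cite[\S5.2.2]{HA}, whose $i$-th stage is $\Sigma^\infty_+\CP^{\lfloor i/k\rfloor}$. Let $\cO(k)\in\cF$ be its dual, truncated at $M$. Thus $\cO(k)$ is a coalgebra in the category of $\EE_1$-algebras in $\cF$. It has one cell $S^{-2w}(kw)$ for each $0\leq w\leq M/k$, and $\cO(k)^0$ is the ring of cochains on $\CP^{\lfloor M/k\rfloor}$. The identity and the $p$-th power map of $S^1$ induce commuting bialgebra maps
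\[
\cO(k)\to\cO(l)\quad(k\leq l),\qquad [p]^*\colon\cO(k)\to\cO(k).
\]

\begin{defn}
For an $\EE_1$-algebra $D$ in $\cF$, let $G_k(D)$ be the space of $\EE_1$-maps $\cO(k)\to D$.
\end{defn}

The coalgebra structure makes $G_k$ lax monoidal. So if $B$ is an $\EE_2$-algebra, then $G_k(B)$ is a monoid, with an endomorphism $[p]$, and it acts on $G_k(B\wedge\cE)$. It also acts, compatibly, on the space $\Map(W,B\wedge Y)$ for every left $\cO(k)$-comodule $W$ and spectrum $Y$. This last action is trivial if the coaction on $W$ is trivial.

Since $\cO(k)_{<k}$ is the unit, $G_k(D_{<k})$ is contractible. If $R$ is a complex oriented $\EE_2$-ring, then $R\wedge\cO(k)$ is the free $\EE_1$-$R$-algebra in $\cF$ on the class $x$, of filtration $k$. So for an $R$-algebra $D$, evaluation at $x$ gives $G_k(D)\simeq\Omega^\infty\Sigma^2D^k$, and
\begin{equation}\label{eq:fiber}
G_k(D)\simeq G_1(D)\times_{G_1(D_{<k})}G_k(D_{<k}).
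\end{equation}
The map in \eqref{eq:fiber} does not depend on the orientation. The description of $G_1(D)$ also holds for $R=X(N)$, provided that $D=D_{<N+1}$.

Let $S^0[s]$ be the free graded $\EE_1$-algebra on a class of degree $-2$ and weight $1$. It has a graded $\EE_2$-structure \cite[\S3.4]{Lurie}. We filter it by weight, view it in $\cF$, and put $R[s]=R\wedge S^0[s]$. If $R$ is complex orientable, then $\pi_0G_1(R[s])$ is a set of truncated power series without constant term, with product given by the formal group law. In particular $G_1(R[s])$ is a group.

\subsection{Multiplication by $p$ on small points}
The next lemma says that $[p]$ acts trivially on points of order $s^{N+1}$. It involves only $\CP^r$, however large $N$ is. Put $C=\cO(N+1)$. Regard $\cO(r+1)$ as a left $C$-comodule through the coalgebra map
\[
\cO(r+1)\longrightarrow C\xrightarrow{[p]^*}C,
\]
and write $\cO(r+1)_{\mathrm{triv}}$ for the same object with the trivial coaction.

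\begin{lem}\label{lem:triv}
The map $\cO(r+1)\to\cO(r+1)\wedge F$ induced by the unit of $F$ refines to a map of $C$-comodules $\varphi\colon\cO(r+1)_{\mathrm{triv}}\to\cO(r+1)\wedge F$.
\end{lem}

\begin{proof}
Let $C'$ be $C$, made into a right $C$-comodule through $[p]^*$. We first refine the composite $C'\to S^0\to F$ of the counit and the unit to a comodule map $e$, where $F$ has filtration zero and trivial coaction.

For a spectrum $Y$, the spectrum of comodule maps $C'\to Y$ is the totalization of the cobar construction $\Hom(C,C^{\wedge\bullet})\wedge Y$. The $k$-th normalized term of $\Hom(C,C^{\wedge\bullet})$ is $\Hom(C,\overline C^{\wedge k})$, where $\overline C$ is the fiber of the counit. For $i,j\leq M$, the spectrum $\Hom(S^0(i),S^0(j))$ is $S^0$ if $i\leq j$ and zero otherwise. So this term is finite, with cells in dimensions $2(w-w')$, where $0\leq w\leq w'$ and $k\leq w'\leq r$. In particular it vanishes for $k>r$. The totalization is therefore $D\wedge Y$, for a finite $(-3r)$-connective spectrum $D$.

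Take $Y=H\FF_p$. The cobar construction then has no positive homotopy groups, so $\pi_0(D\wedge H\FF_p)$ is the equalizer of the first two cofaces on $\pi_0$. The cofaces of the counit are the trivial endomorphism of $C$ and $[p]^*$. They lie in
\[
\pi_0(\Hom(C,C)\wedge H\FF_p)\cong\FF_p^{\,r+1},
\]
where a class is recorded by its degrees on the cells of $C$. These degrees are $(1,0,\dots,0)$ and $(1,p,\dots,p^r)$, which agree. So the counit defines a class in $\pi_0(D\wedge H\FF_p)$. The spectrum $D\wedge(H\FF_p/F)$ is $(2q-1-3r)$-connective, and $3r\leq2q-2$ because $n\geq2$. Hence the class lifts to $\pi_0(D\wedge F)$, giving $e$.

We now define $\varphi$ to be adjoint to the composite
\[
\cO(r+1)\simeq C\,\square_C\,\cO(r+1)\longrightarrow C'\,\square_C\,\cO(r+1)\xrightarrow{\ e\ }F\,\square_C\,\cO(r+1).
\]
The first cotensor product uses the untwisted coactions, and the middle map is induced by the coalgebra map $[p]^*$. The underlying map of $\varphi$ is the coaction followed by $e\wedge1$, which is as required.
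\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Let $P\in G_1(X(N)[s]_{<N+1})$ be the point with $x\mapsto s$. The image of $[p]P$ in $G_1((X(N)[s]\wedge\cE)_{<r+1})$ corresponds to $\sum_{j\leq r}c_js^j$. For $j\leq r$, the class $c_j$ is zero in
\[
\pi_{2j-2}(X(N)\wedge F)\cong H_{2j-2}(X(N);\FF_p),
\]
and hence in $\pi_*(X(N)\wedge\cE)$. So we may fix a path from this image to the contractible space $G_{r+1}((X(N)[s]\wedge\cE)_{<r+1})$.

Let $R$ be a complex orientable $\EE_2$-ring under $X(N)$. Define $\cP(R)$ to be the space of lifts of $P$, that is, the fiber over $P$ of
\[
G_1(R[s])\longrightarrow G_1(R[s]_{<N+1}).
\]
This is a map of groups which is onto on $\pi_0$. By \eqref{eq:fiber}, $\cP(R)$ is a torsor under the group $H(R)=G_{N+1}(R[s])$. Consider the square
\[
\begin{array}{ccc}
G_1(R[s])&\xrightarrow{\ [p]\ }&G_1(R[s]\wedge\cE)\\
\downarrow&&\downarrow\\
G_1(R[s]_{<N+1})&\xrightarrow{\ [p]\ }&G_1((R[s]\wedge\cE)_{<r+1}).
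\end{array}
\]
It is $H(R)$-equivariant if $H(R)$ acts on the right column through $[p]$. The action on the bottom row factors through the contractible group $G_{N+1}(R[s]_{<N+1})$. Take vertical fibers, using $P$, the chosen path, and \eqref{eq:fiber}. This gives an equivariant map $\cP(R)\to G_{r+1}(R[s]\wedge\cE)$. Now forget the algebra structure, smash with $F$, and precompose with $\varphi$. We obtain an equivariant map
\[
\cP(R)\longrightarrow\Map(\cO(r+1)_{\mathrm{triv}},R[s]\wedge\cE\wedge F).
\]
The action on the target is trivial, and the homotopy quotient of $\cP(R)$ is contractible. We have thus constructed a map
\[
\theta_R\colon\cO(r+1)\longrightarrow R[s]\wedge\cE\wedge F,
\]
naturally in $R$.

Apply this to the cosimplicial $\EE_2$-ring $X(N)\wedge MU^{\wedge\bullet+1}$ and totalize. Bounded below spectra are $MU$-nilpotent complete, so we get
\[
\theta\colon\cO(r+1)\longrightarrow X(N)[s]\wedge\cE\wedge F .
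\]
Since $\lfloor M/(r+1)\rfloor\leq N$, the orientation $x$ is defined in $\pi_{-2}(X(N)\wedge\cO(r+1)^0)$. Extending $\theta$ linearly over $X(N)$, we may write
\[
\theta(x)=\sum_{j\leq M}\gamma_js^j,\qquad\gamma_j\in\pi_{2j-2}(X(N)\wedge\cE\wedge F).
\]

It remains to find the image of $\gamma_j$ over $MU$. By naturality for $X(N)\wedge MU\to MU$, the map $\theta$ becomes $\theta_{MU}$. We can compute this from any point of $\cP(MU)$, and we use the point with $x\mapsto s$. The restriction of $\theta_{MU}$ to $\cO(1)$ then sends $x$ to $[p](s)\wedge1\wedge1$. So $\gamma_j$ maps to $c_j\wedge1\wedge1$, and we finish by applying $F\to\cE$. \qed

\part{The Galois Closure}

\section{The telescopic Lubin--Tate tower}\label{sec:tower}

Let $U_N\subseteq\GG_n$ be the group of automorphisms $g$ of the Honda law over $\FF_q$ with $g(x)\equiv x$ modulo $x^{N+1}$. These are open normal subgroups with trivial intersection. Put $H_N=\GG_n/U_N$. Galois extensions are meant in the sense of \cite{Rognes}.

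\begin{thm}\label{thm:tower}
There are faithful $H_N$-Galois extensions $R_N$ of $L_{T(n)}S^0$ and equivariant maps of $\EE_\infty$-rings $R_1\to R_2\to\cdots\to E$. The map $\colim R_N\to E$ is a $K(n)$-equivalence.
\end{thm}

Let $X(N)P\simeq\bigvee_i\Sigma^{2i}X(N)$ be the Thom spectrum over $\Omega U(N)$. We construct $R_N$ by descent along the $\EE_2$-ring $A=X(N)P\wedge T$. By Theorem~\ref{thm:desc}, the thick $\wedge$-ideal generated by $A$ contains $T\wedge T$, and hence $T$. In particular, $A\wedge-$ detects equivalences of $T(n)$-local spectra.

\begin{lem}\label{lem:descent}
Let $M^\bullet$ be a cartesian semicosimplicial module over $A^{\wedge\bullet+1}$. Then $\lim M^\bullet$ is $T(n)$-local, and $A\wedge\lim M^\bullet\simeq M^0$.
\end{lem}

\begin{proof}
The injective maps form a coinitial subcategory of $\Delta$. So $M^\bullet$ extends to a cartesian cosimplicial module with the same limit. Its terms are $T$-modules, hence $T(n)$-local. The object $A\wedge M^\bullet\simeq M^{\bullet+1}$ is split, with totalization $M^0$. The spectra $Y$ for which $Y\wedge M^\bullet$ has pro-constant $\Tot$-tower form a thick $\wedge$-ideal. It contains $A$, hence $T$, and $T\wedge M^\bullet\simeq V\wedge M^\bullet$. Since $V$ is finite,
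\[
A\wedge\Tot M^\bullet\simeq X(N)P\wedge\Tot(V\wedge M^\bullet)\simeq\Tot(A\wedge M^\bullet)\simeq M^0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Write $U=U_N$, $H=H_N$ and $\Gamma^k=E_0(A^{\wedge k+1})$. The reduced quotient of $\Gamma^0$ is
\[
K_0X(N)P=\FF_q[b_0^{\pm1},b_1,\dots,b_{N-1}].
\]
It represents coordinates modulo degree $N+1$ on the Honda formal group. The group $U$ acts trivially on it, and $H$ acts freely on its geometric points. Indeed, an element which fixes a point fixes $\FF_q$ and an $N$-jet of a coordinate, so it lies in $U$. The map $(\Gamma^0)^U\to K_0X(N)P$ is an $F$-isomorphism, because $U$ has finite orbits on $\Gamma^0$. So $H$ acts freely on the geometric points of $\Spec(\Gamma^0)^U$, and hence on those of every $\Spec(\Gamma^k)^U$. Thus $(\Gamma^k)^{\GG_n}\to(\Gamma^k)^U$ is a finite \'etale $H$-Galois extension \cite[V.2]{SGA}. These extensions form a cartesian diagram as $k$ varies, since an equivariant map of torsors is an isomorphism.

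By Corollary~\ref{cor:F}, the map $\pi_0A^{\wedge k+1}\to(\Gamma^k)^{\GG_n}$ induces a universal homeomorphism. By the topological invariance of finite \'etale covers \cite[IX.4.10]{SGA}, our diagram is the base change of a unique cartesian diagram of $H$-Galois extensions $\pi_0A^{\wedge k+1}\to\Lambda^k$.

For an $\EE_2$-ring $B$, the functor $\pi_0$ is an equivalence from \'etale $B$-algebras to \'etale $\pi_0B$-algebras, and $\EE_2$-maps under $B$ out of an \'etale algebra are determined on $\pi_0$ \cite[Theorem 7.5.0.6 and \S7.5.4]{HA}. So $\Lambda^\bullet$ is realized by a cartesian semicosimplicial $\EE_2$-ring $\widetilde A^\bullet$ under $A^{\wedge\bullet+1}$, with an action of $H$. Define
\[
R_N=\lim\widetilde A^\bullet .
\]
Lemma~\ref{lem:descent} gives $A\wedge R_N\simeq\widetilde A^0$, which is faithfully flat over $A$. Hence $R_N$ is faithful. The map $R_N\wedge R_N\to\prod_HR_N$ is a $T(n)$-equivalence, as we can check after smashing with $A$. Also
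\[
R_N^{hH}\simeq\lim A^{\wedge\bullet+1}\simeq L_{T(n)}S^0 .
\]

The construction is natural in $N$, which gives maps $R_N\to R_{N+1}$. The homomorphisms $\Lambda^k\to\Gamma^k$ give maps $\widetilde A^\bullet\to E\wedge A^{\wedge\bullet+1}$. In the limit we get compatible maps $R_N\to E$, equivariant for $\GG_n\to H$.

So far these are $\EE_2$-rings. But $R_N$ is homotopy commutative, and the product decomposition of $R_N\wedge R_N$ makes it separable in the $T(n)$-local homotopy category. By Ramzi's theorem \cite[Theorem B]{Ramzi}, such an algebra has a unique $\EE_\infty$-structure, and its space of $\EE_\infty$-maps to any $T(n)$-local $\EE_\infty$-ring is the discrete set of homotopy ring maps. So the actions and maps above lift uniquely.

Finally, base change of the Galois condition along $R_N\to E$ shows that
\begin{equation}\label{eq:homology}
E_*(R_N\wedge Y)\cong\map(H_N,E_*Y)
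\end{equation}
for every $T$-module $Y$. For $Y=T$, the colimit over $N$ is the ring of continuous maps $\map(\GG_n,E_*/J)$, which is $E_*(E\wedge T)$ \cite{DH}. This proves the last claim.
\end{proof}

\begin{cor}\label{cor:functions}
For every $\EE_2$-ring $B$, the map $R_N\to E$ induces an $F$-isomorphism $\pi_0(B\wedge T\wedge R_N)\to E_0(B\wedge T)^{U_N}$. In particular it induces an $F$-isomorphism
\[
\pi_0(X(N)\wedge T\wedge R_N)\longrightarrow K_0X(N).
\]
\end{cor}

\begin{proof}
Combine Corollary~\ref{cor:F} with \eqref{eq:homology}. For the second claim, $U_N$ acts trivially on the reduced quotient $K_0X(N)$ of $E_0(X(N)\wedge T)$.
\end{proof}

\section{Orienting the tower}\label{sec:orient}

Let $Z$ be the spectrum of Proposition~\ref{prop:Z}, and put $Z'=T\wedge Z^{\wedge2n}$. It is small and non-zero, and it does not depend on $N$.

\begin{thm}\label{thm:orient}
Let $m\geq n$ and $N=p^{m+1}-1$. Then $Z'\wedge R_N$ admits the structure of an $X(N)$-module.
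\end{thm}

\begin{proof}
For $1\leq k\leq N-1$, define $e_k\in\pi_*MU$ by
\[
e_k=\begin{cases}c_{qp^j},&k+1=p^j\text{ with }1\leq j\leq m;\\ x_k,&\text{otherwise.}\end{cases}
\]
Let $\bar e_k$ be its Hurewicz image in $K_*MU$. By Lemma~\ref{lem:formulas}, $\bar e_k$ lies in $K_*[b_1,\dots,b_k]$, it has a unit as leading coefficient in $b_k$, and $\partial\bar e_k/\partial b_k$ is a unit. It vanishes at the origin, since $e_k$ maps to zero in $K_*$. So the $\bar e_k$ form a regular sequence, and
\[
\Lambda=K_*[b_1,\dots,b_{N-1}]/(\bar e_1,\dots,\bar e_{N-1})\cong K_*\times\Lambda'
\]
is finite \'etale over $K_*$. The first factor corresponds to the origin.

We realize this quotient. All the $e_k$ lie in $\pi_*X(N)$, except perhaps the $n$ classes $c_{qp^j}$ with $m-n<j\leq m$. These satisfy $qp^j\leq p^{n-1}(N+1)$. So Theorem~\ref{thm:rigid}, with $\cE=\tau_{\geq0}\End(Z)$, gives for each of them an $X(N)$-linear self-map of $X(N)\wedge Z\wedge Z$ which becomes multiplication by $e_k$ over $MU$. As $K_*X(N)\to K_*MU$ is injective, this self-map induces multiplication by $\bar e_k$ in $K$-homology.

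Take the smash product over $X(N)$ of the cofibers of these $n$ self-maps and the cofibers $X(N)/e_k$ of the other classes. Smash the result with $T$ and call it $W$. This is a perfect $X(N)\wedge T$-module under $X(N)\wedge Z'$. Forming the cofibers one at a time and using regularity, we find
\[
K_*W\cong\Lambda\otimes_{K_*}K_*Z'.
\]
By Proposition~\ref{prop:finite}, $W$ is perfect over $T$.

Now put $B=X(N)\wedge T\wedge R_N$ and $W'=W\wedge R_N$. Then $W'$ is perfect over both $B$ and $T\wedge R_N$. Choose an element of $K_0X(N)$ which maps to $(1,0)\in\Lambda$. By Corollary~\ref{cor:functions}, a power of it lifts to a class $\varepsilon\in\pi_0B$. This class acts on
\[
\pi_*(K\wedge_{R_N}W')\cong\Lambda\otimes_{K_*}K_*Z'
\]
as the projection onto the first factor.

A $T\wedge R_N$-module $Y$ is $K(n)$-acyclic if $K\wedge_{R_N}Y=0$. Indeed, this condition forces $E\wedge_{R_N}Y=0$, since the homotopy of that spectrum is $\mathfrak m$-power torsion. And $E\wedge Y$ is a finite product of $\GG_n$-conjugates of $E\wedge_{R_N}Y$.

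Apply this remark to the telescope of $\varepsilon^2-\varepsilon$. By Lemma~\ref{lem:nil}, that class acts nilpotently on $W'$. So the $B$-module $W'[\varepsilon^{-1}]$ is a retract of $W'$, and is perfect over $T\wedge R_N$. The composite
\[
Z'\wedge R_N\longrightarrow X(N)\wedge Z'\wedge R_N\longrightarrow W'[\varepsilon^{-1}]
\]
is a map between perfect $T\wedge R_N$-modules, and it becomes an equivalence after applying $K\wedge_{R_N}-$. Its cofiber is $K(n)$-acyclic, hence zero by Lemma~\ref{lem:nil}. The target is an $X(N)$-module, which proves the theorem.
\end{proof}

\section{The colimit of the tower, and its consequences}

Put $R=L_{T(n)}\colim_NR_N$.

\begin{thm}\label{thm:main}
For every prime $p$ and every $n\geq1$, the map $R\to E_n$ is an equivalence of $\EE_\infty$-rings.
\end{thm}

\begin{proof}
For $n=1$ we take $R_N=E^{hU_N}$ and use \cite{Mahowald,Miller,DH}. So let $n\geq2$.

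Let $Y$ be a $K(n)$-acyclic spectrum, and let $\alpha\in\pi_*(Z'\wedge R_{N_0}\wedge Y)$. Since $MU\wedge Z'\wedge Y=0$, the class $\alpha$ dies after smashing with $MU$. It therefore dies after smashing with $X(N)$, for some $N=p^{m+1}-1\geq N_0$ with $m\geq n$. By Theorem~\ref{thm:orient}, the unit map
\[
Z'\wedge R_N\wedge Y\longrightarrow X(N)\wedge Z'\wedge R_N\wedge Y
\]
is split injective. Hence $\alpha$ dies in $\pi_*(Z'\wedge R_N\wedge Y)$. It follows that $Z'\wedge R\wedge Y=0$, and so $T\wedge R\wedge Y=0$ by Lemma~\ref{lem:small}.

Now let $Y$ be the cofiber of $R\to E$. It is $K(n)$-acyclic by Theorem~\ref{thm:tower}. It is an $R$-module, hence a retract of $R\wedge Y$. So $T\wedge Y=0$. As $R$ and $E$ are $T(n)$-local, $Y=0$.
\end{proof}

\begin{rem}
Adjoining all roots of unity of order prime to $p$ turns $E$ into the Lubin--Tate theory over $\overline\FF_p$. That ring has no non-trivial connected finite Galois extension \cite{BR,Mathew}, and its $T(n)$-local modules are $K(n)$-local. It is therefore the separable closure of $L_{T(n)}S^0$.
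\end{rem}

\begin{cor}\label{cor:descent}\
\begin{enumerate}
\item A spectrum $Y$ is $K(n)$-acyclic if and only if $\colim_N\pi_*(T\wedge R_N\wedge Y)=0$.
\item For every spectrum $Y$ we have $L_{K(n)}Y\simeq\Tot L_{T(n)}(R^{\wedge\bullet+1}\wedge Y)$. So a $T(n)$-local spectrum is $K(n)$-local if and only if it satisfies descent along the Galois tower.
\item Let $B$ be a $T(n)$-local $\EE_\infty$-ring with $\pi_0B$ connected, all of whose finite Galois extensions split. Then $B$ is an $E$-algebra, and in particular is $K(n)$-local.
\end{enumerate}
\end{cor}

\begin{proof}
The colimit in (1) is $E_*(T\wedge Y)$. The cosimplicial object in (2) is the $K(n)$-local $E$-based Adams resolution, which converges to $L_{K(n)}Y$ \cite[Appendix A]{DH}. In (3), the spaces of $\EE_\infty$-maps $R_N\to B$ are finite non-empty sets, so their inverse limit is non-empty.
\end{proof}

\begin{cor}\label{cor:stab}
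Let $B$ be an $\EE_2$-ring such that $\GG_n$ acts on the geometric points of $\Spec E_0(B\wedge V)$ with finite stabilizers. Then $B\wedge T$ is $K(n)$-local.
\end{cor}

\begin{proof}
Choose $N$ with $U_N$ torsion free, so that it acts freely on these points. For $N'\geq N$, the group $Q=U_N/U_{N'}$ acts freely on the geometric points of $\Spec\pi_0(B\wedge T\wedge R_{N'})$, by Corollary~\ref{cor:functions}. So that ring has an element of trace $1$, and $\pi_*(B\wedge T\wedge R_{N'}\wedge Y)$ has no higher $Q$-cohomology for any $Y$. By finite Galois descent, its invariants are $\pi_*(B\wedge T\wedge R_N\wedge Y)$. Thus this last group injects into the colimit over $N'$.

If $Y$ is $K(n)$-acyclic, the colimit is zero by Corollary~\ref{cor:descent}(1). Since $R_N$ is faithful, $B\wedge T\wedge Y=0$. Take $Y$ to be the fiber of $S^0\to L_nS^0$. Then $B\wedge T\simeq L_n(B\wedge V)$, which is $K(n)$-local.
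\end{proof}

We end by returning to invertible spectra. The $J$-construction of \cite{BBGHPS} twists a sphere by a representation $W$ of a finite quotient of $\GG_n$. Its telescopic form is $(R_N\wedge S^W)^{hH_N}$, which becomes a sphere over $R_N$. Our last result says that every invertible $T(n)$-local spectrum behaves in this way modulo a finite complex of type $n$.

\begin{cor}\label{cor:pic}
Let $X$ be an invertible $T(n)$-local spectrum. There is an $i\in\{0,1\}$ such that, for every finite spectrum $Y$ of type $n$ and all large $N$, there is an equivalence of $R_N$-modules
\[
R_N\wedge X\wedge Y\simeq\Sigma^iR_N\wedge Y .
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} and \cite{HMS}, we have $L_{T(n)}(R\wedge X)\simeq\Sigma^iR$ as $R$-modules, with $i=0$ or $1$. The spectra $X\wedge Y$ and $L_{T(n)}Y$ are compact in the $T(n)$-local category. So after smashing with $Y$, this equivalence, its inverse, and the homotopies showing that they are inverse are all defined over some $R_N$.
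\end{proof}

\end{document}
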